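\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\rme}{\mathrm e}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\thit}{t_{\rm hit}}
\newcommand{\tcov}{t_{\rm cov}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\taucov}{\tau_{\rm cov}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title{Cutoff for Lamplighter Chains on Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

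\begin{document}
\maketitle

\begin{abstract}
We study the lamplighter chain over a lazy reversible Markov chain, for instance the lazy simple random walk on a finite connected graph. We show that a sequence of such chains has total variation cutoff if and only if the maximal hitting time $\thit$ of the base chain is of smaller order than its cover time $\tcov$. Thus Peres' product condition characterizes cutoff in this whole class, where cutoff had been established one family of graphs at a time. The cutoff window is $O(\sqrt{\thit\tcov})$, and this order is attained. The proof splits the run of the walk into two phases and treats the second as a thinning of the set left unvisited by the first. A comparison with the extremes of the discrete Gaussian free field then places the cutoff at the cover time for a large class of graphs, including graphs of polynomial growth with logarithmic effective resistances.
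\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and results}

\subsection{Setup and main results}

Let $P$ be an irreducible aperiodic transition matrix on a set $V$ with $n\ge2$ elements. Write $\pi$ for its stationary distribution and $X=(X_t:t\ge0)$ for the associated discrete time chain, which we call the \emph{base chain}. It is \emph{lazy} if $P(x,x)\ge1/2$ for all $x$. With $\tau_y:=\min\{t\ge0:X_t=y\}$ and $\taucov:=\max_y\tau_y$, its maximal hitting time and its cover time are
\begin{equation}
\thit:=\max_{x,y\in V}\bbE_x\tau_y\,,\qquad \tcov:=\max_{x\in V}\bbE_x\taucov\,.
\end{equation}

Fix an integer $q\ge2$ and place at every point of $V$ a lamp with values in $\bbZ_q$. The \emph{lamplighter chain} $(\sigma_t,X_t)$ lives on $\bbZ_q^V\times V$. In one step $X$ moves according to $P$, and the lamps at the points of departure and arrival receive independent uniform values (one value, if the two points coincide). The stationary distribution is $\Pi:=Q\otimes\pi$, where $Q$ is uniform on $\bbZ_q^V$. Adding a fixed configuration to the lamps commutes with the dynamics, so we may always take $\sigma_0\equiv0$. We set
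\begin{equation}
d_x(t):=\big\|\bbP_x\big((\sigma_t,X_t)\in\cdot\,\big)-\Pi\big\|_{\rm TV}\,,\qquad
\tmix(\eps):=\min\big\{t:\max_x d_x(t)\le\eps\big\}\,,
\end{equation}
and $\tmix:=\tmix(1/4)$. A sequence of lamplighter chains has \emph{cutoff} if $\tmix(\eps)/\tmix(1-\eps)\to1$ for every $\eps\in(0,1/2)$. Our main result is:

\begin{mainthm}\label{t:A}
There is a universal constant $C$ such that for every lazy reversible base chain, every $q\ge2$ and every $\eps\in(0,1/2)$,
\begin{equation}\label{e:A}
\tmix(\eps)-\tmix(1-\eps)\le C\Big(\sqrt{\thit\,\tcov\log(1/\eps)}+\thit\log(1/\eps)\Big)\,.
\end{equation}
A sequence of lamplighter chains over lazy reversible base chains has cutoff if and only if $\thit/\tcov\to0$.
\end{mainthm}

Several comments are in order. The theorem assumes nothing about degrees, symmetry or geometry, and $q$ may vary along the sequence. A version of~\eqref{e:A} also holds without laziness or reversibility (Theorem~\ref{t:gen}). Neither term in~\eqref{e:A} can be improved: see Proposition~\ref{p:ex} for the first and~\eqref{e:tail} for the second.

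The criterion is easy to check for the lazy simple random walk on a graph. By Feige's bound $\tcov\ge(1-o(1))n\log n$~\cite{Feige}, there is cutoff whenever $\thit=o(n\log n)$, and in particular over every sequence of bounded degree expanders. By the bound $\tcov\ge cn(\log n)^2$ of Jonasson and Schramm~\cite{JS} and the commute time identity, there is cutoff over bounded degree planar graphs whenever all effective resistances are $o((\log n)^2)$.

When there is cutoff, it occurs between $\frac12\tcov$ and $\tcov$ (Proposition~\ref{p:rough}). Our second result gives a condition under which it occurs at the upper end. Let $R(x,y)$ denote the effective resistance between two vertices of a graph with unit resistances on its edges.

\begin{mainthm}\label{t:B}
Let the base chain be the lazy simple random walk on a connected graph with $n\ge4$ vertices and $m$ edges. Let $r\ge0$ be the least number such that $|\{y:R(x,y)\le r\}|\ge2\log_qn$ for every vertex $x$. Then, with $C$ universal,
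\begin{equation}\label{e:B}
\tcov-C\sqrt{\tcov\,(\thit+m\,r\log n)}\;\le\;\tmix\;\le\;\tcov+C\sqrt{\tcov\,\thit}\,.
\end{equation}
\end{mainthm}

Since always $r\le2\log_2n$, every sequence of graphs with $\thit+m(\log n)^2=o(\tcov)$ has cutoff at $\tcov$. For graphs that behave like the plane, $r$ is much smaller. Below, $\operatorname{dist}$ is the graph distance.

\begin{cor}\label{c:log}
Consider connected graphs in which, for some fixed $K$, every ball of radius $\rho\ge1$ has at most $K\rho^K$ vertices and
\[
K^{-1}\log\big(1+\operatorname{dist}(x,y)\big)\le R(x,y)\le K\log\big(1+\operatorname{dist}(x,y)\big)\qquad\text{for all }x,y\,.
\]
Then for every $\eps\in(0,1)$, as $n\to\infty$,
\[
\tmix(\eps)=\Big(1+O_{K,\eps}\big(\sqrt{\log\log n/\log n}\,\big)\Big)\tcov\,.
\]
\end{cor}

We do not obtain a formula for the ratio $\tmix/\tcov$ on a general graph, and the proof of Theorem~\ref{t:A} does not compute it.

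\subsection{Context and historical background}

Most proofs of cutoff determine the mixing time explicitly, and there are few classes of chains in which cutoff can be decided without doing so. For reversible chains a necessary condition is that the relaxation time be of smaller order than the mixing time. This is the \emph{product condition}, which Peres proposed in 2004 as a criterion for natural families. Examples of Aldous and Pak show that it is not sufficient in general; see~\cite[Chapter~18]{LP}. It was shown to suffice for birth-and-death chains by Ding, Lubetzky and Peres~\cite{DLuP}, and for trees by Basu, Hermon and Peres~\cite{BHP}. Salez~\cite{Salez} obtained a related criterion under non-negative curvature.

Peres and Revelle~\cite{PR} showed that the relaxation time of the lamplighter chain is of order $\thit$ and that its mixing time is of order $\tcov$; see also~\cite[Chapter~19]{LP}. For lamplighters the product condition therefore reads $\thit=o(\tcov)$. By a theorem of Aldous~\cite{Aldous91}, this is the condition under which the cover time is concentrated. That does not yield cutoff, because the lamps may look uniform long before the graph is covered. What matters is whether the unvisited set can be detected among random lamps, and this depends on its geometry.

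Cutoff was accordingly proved case by case. H\"aggstr\"om and Jonasson~\cite{HJ} treated the complete graph and the cycle. Peres and Revelle~\cite{PR} proved cutoff at $\tcov$ for the two dimensional torus, using the work of Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ}. Miller and Peres~\cite{MP} proved cutoff at $\frac12\tcov$ under local transience and further regularity assumptions, covering tori of dimension at least three and the hypercube. Dembo, Ding, Miller and Peres~\cite{DDMP} found that thin three dimensional tori realize the intermediate locations. Dembo, Kumagai and Nakamura~\cite{DKN} proved cutoff for fractal graphs of spectral dimension above two, and its absence below two. To our knowledge, the sufficiency of the product condition for lamplighter chains was open, even over vertex-transitive graphs. Theorem~\ref{t:A} settles it, and Corollary~\ref{c:log} locates the cutoff under the logarithmic resistance growth typical of spectral dimension two.

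Our approach is taken from the proof by Louidor and Saglietti~\cite{LS24} of tightness for the cover time of wired planar domains, which was followed by the limit laws in~\cite{LS26,Zhou}. They divide the run of the walk into a long phase A and a short phase B. The unvisited set is then the intersection of the sets missed in the two phases, so phase B thins the outcome of phase A, and its effect can be estimated uniformly over the sets that phase A may produce. They study phase A by comparing the unvisited set with the extremal set of the discrete Gaussian free field (DGFF), a connection that goes back to Ding, Lee and Peres~\cite{DLP}. We use the separation into phases to prove Theorem~\ref{t:A}, with the thinning now acting on statistical tests for the lamps. We use the comparison with the DGFF, in the form due to Lupu~\cite{Lupu} and Zhai~\cite{Zhai}, to prove Theorem~\ref{t:B}. Other borrowed ideas are credited in Subsection~\ref{ss:overview}.

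\section{Top-level proof}\label{s:top}

Here we reduce Theorem~\ref{t:A} to one statement about each phase and to some rough bounds on the mixing time. Unless stated otherwise, the base chain is only assumed irreducible and aperiodic.

\subsection{Notation}

Logarithms without a base are natural, and $C,c$ are positive universal constants that may change from line to line. We write $\cF_t:=\sigma(X_0,\dots,X_t)$ for the filtration of the base chain alone, and abbreviate
\begin{equation}
H:=\thit\,,\qquad w:=\sqrt{\thit\,\tcov}\,,\qquad u_\ell:=6w\sqrt\ell+16H\ell\quad(\ell>0)\,.
\end{equation}
Note that $1\le H\le w\le\tcov$. Let $\theta$ be the least integer such that
\begin{equation}\label{e:theta}
\theta\ge2H\qquad\text{and}\qquad\max_x\|P^\theta(x,\cdot)-\pi\|_{\rm TV}\le1/4\,.
\end{equation}
For lazy reversible chains $\theta\le3H$ (Lemma~\ref{l:rw}). Finally, put $t_x(\eps):=\min\{t:d_x(t)\le\eps\}$. As $d_x$ is non-increasing, $\tmix(\eps)=\max_xt_x(\eps)$.

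\subsection{Reduction to the unvisited set}

For a configuration $\sigma\in\bbZ_q^V$ let $\cZ(\sigma):=\{x:\sigma(x)=0\}$. For $U\subseteq V$ let $\sigma^U$ be obtained from $\sigma$ by setting the lamps in $U$ to zero, and let $Q^U$ be the law of $\sigma^U$ under $Q$. Its density with respect to $Q$ is
\begin{equation}
f_U(\sigma):=q^{|U|}1_{\{U\subseteq\cZ(\sigma)\}}\,.
\end{equation}
The unvisited set at time $t$ is $U_t:=V\setminus\{X_0,\dots,X_t\}$. By construction,
\begin{equation}\label{e:planted}
\text{for $t\ge1$, the conditional law of $\sigma_t$ given $X$ is $Q^{U_t}$.}
\end{equation}

A function $\phi$ on $\bbZ_q^V$ is \emph{monotone} if $\cZ(\sigma)\subseteq\cZ(\sigma')$ implies $\phi(\sigma)\le\phi(\sigma')$. A set $A\subseteq\bbZ_q^V$ is monotone if its indicator is. We think of $A$ as a test. Its probability of a false alarm is $Q(A)$, and its power against the set $U$ is
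\begin{equation}
g_A(U):=Q^U(A)\,.
\end{equation}
By~\eqref{e:planted}, $\bbP_x(\sigma_t\in A)=\bbE_x\,g_A(U_t)$ for $t\ge1$.

The general form of~\eqref{e:A} is:

\begin{thm}\label{t:gen}
For every irreducible aperiodic base chain, $q\ge2$, $\eps\in(0,1/2)$ and $x,y\in V$,
\[
t_y(\eps)-t_x(1-\eps)\le C\Big(w\sqrt{\log(1/\eps)}+\theta\log(1/\eps)\Big)\,.
\]
\end{thm}

To turn this into a criterion we also need the following bounds, which are essentially known~\cite{PR,MP}. We include a proof in the generality that we require.

\begin{prop}\label{p:rough}
For every irreducible aperiodic base chain and $q\ge2$,
\begin{equation}\label{e:rough}
\tfrac12\tcov-Cw\le\tmix\le\tcov+C(w+\theta)\,.
\end{equation}
If the base chain is lazy and reversible, then also
\begin{equation}\label{e:tail}
\tmix(\eps)\ge\tfrac14H\log\tfrac1{2\eps}\,,\qquad\eps\in(0,1/2)\,.
\end{equation}
\end{prop}

\subsection{Separation into Phases A and B}

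Let phase A consist of the first $t$ steps and phase B of the next $s$ steps. Then
\begin{equation}\label{e:split}
U_{t+s}=U_t\cap W\,,\qquad W:=V\setminus\{X_t,\dots,X_{t+s}\}\,.
\end{equation}
Phase A will have length of order $\tcov$, and phase B length of order $\theta\log(1/\eps)$.

\subsubsection{Phase A}

The first statement says that a monotone test which has some power at time $t$ has some power, slightly earlier, against nearly every realization of the unvisited set.

\begin{thm}[Phase A]\label{t:phA}
Let $\eps\in(0,1/2)$ and $\ell:=\log(8/\eps)$. Suppose that $A$ is monotone, that $Q(A)<\eps/4$, and that $\bbE_y\,g_A(U_t)\ge\eps/2$ for some $y$ and $t$. Then for all $x\in V$ and all integers $0\le t'\le t-2u_\ell-H$,
\[
\bbP_x\big(g_A(U_{t'})<\eps/4\big)\le\eps/8\,.
\]
\end{thm}

\subsubsection{Phase B}

Phase B is used twice. Part (1) below turns a positive distance from equilibrium at the end of the phase into a monotone test, with very few false alarms, at its beginning. Part (2) turns a small but reliable power at the end of the phase into a distance close to one at its beginning.

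\begin{thm}[Phase B]\label{t:phB}
Let $k,t\ge1$ be integers and put $s:=k\theta$ and $\delta:=2^{-k}$.
\begin{enumerate}
\item[(1)] For every $y\in V$ there is a monotone set $A$ such that
\[
Q(A)\le\delta^{1/2}\qquad\text{and}\qquad\bbE_y\,g_A(U_t)\ge d_y(t+2s)-2\delta^{1/4}\,.
\]
\item[(2)] For every $x\in V$, $A\subseteq\bbZ_q^V$ and $a\in(0,1]$,
\[
d_x(t)\ge1-2\,\bbP_x\big(g_A(U_{t+s})<a\big)-\frac{4\delta}{a^2}-\frac{4Q(A)}a\,.
\]
\end{enumerate}
\end{thm}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:gen}]
Let $k:=\lceil4\log_2(8/\eps)\rceil$, so that $\delta=2^{-k}\le(\eps/8)^4$. Put $s:=k\theta$, $\ell:=\log(8/\eps)$ and $b:=\lceil2u_\ell+H\rceil$. Since $\ell\le4\log(1/\eps)$, it is enough to prove that
\begin{equation}\label{e:goal}
t_y(\eps)-t_x(1-\eps)\le3s+b+1\,.
\end{equation}
Define
\[
t_3:=t_y(\eps)-1\,,\qquad t_2:=t_3-2s\,,\qquad t_1:=t_2-b\,,\qquad t_0:=t_1-s\,.
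\]
If $t_0\le0$ then~\eqref{e:goal} is trivial, so assume that $t_0\ge1$.

Since $d_y(t_3)>\eps$, part (1) of Theorem~\ref{t:phB} provides a monotone set $A$ with
\[
Q(A)\le\eps^2/64\qquad\text{and}\qquad\bbE_y\,g_A(U_{t_2})\ge\eps-\eps/4\ge\eps/2\,.
\]
Theorem~\ref{t:phA} then gives $\bbP_x(g_A(U_{t_1})<\eps/4)\le\eps/8$. Part (2) of Theorem~\ref{t:phB}, with $a=\eps/4$, now yields
\[
d_x(t_0)\ge1-\frac\eps4-\frac{\eps^2}{64}-\frac\eps4>1-\eps\,.
\]
Hence $t_x(1-\eps)>t_0$, which implies~\eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
As $\theta\le3H$, the bound~\eqref{e:A} is a special case of Theorem~\ref{t:gen}. If $\thit/\tcov\to0$, the right-hand side of~\eqref{e:A} is $o(\tcov)$ for fixed $\eps$, while $\tmix\ge(\frac12-o(1))\tcov$ by~\eqref{e:rough}. So there is cutoff.

Conversely, suppose that there is cutoff, and fix $\eps\in(0,1/4)$. By~\eqref{e:tail} and~\eqref{e:rough}, eventually along the sequence
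\[
\tfrac14H\log\tfrac1{2\eps}\le\tmix(\eps)\le2\,\tmix\le C\tcov\,.
\]
Since $\eps$ is arbitrary, $H/\tcov\to0$.
\end{proof}

\subsection{Overview of the rest of the proof}\label{ss:overview}

The density of the lamps is an average of the functions $f_U$, and so it is monotone. The best tests are therefore monotone, and their power $g_A(U_t)$ decreases along every trajectory. Theorem~\ref{t:phA} thus amounts to concentration of the time at which $U_t$ leaves an increasing family of sets. The \emph{Concentration Lemma} proves this for all such families at once. Its martingale argument descends from Aldous' work on increasing set-valued processes~\cite{Aldous16}. For the cover time of a reversible chain, a bound of the same strength was proved by Zhai~\cite{Zhai} through the DGFF.

About phase B we know only that each single point belongs to $W$ with probability at most $\delta$. The points of $W$ may be strongly correlated. The \emph{Thinning Lemma} shows that the one-point bound is enough to contract variances by a factor $\delta$. It is a Fourier computation in the spirit of the revealment bounds for Boolean functions~\cite{SS}. In part (1) of Theorem~\ref{t:phB} we apply it to a truncated density, following a device of Salez~\cite{Salez}. In part (2) we apply it conditionally on phase A, to show that the lamps already visited have almost no influence on the chance of passing the test after phase B.

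\subsection*{Organization of the paper}

Section~\ref{s:pre} collects standard facts, whose proofs are left to Appendix~\ref{s:app}. The two lemmas just described are in Section~\ref{s:key}, and Section~\ref{s:phases} deduces Theorems~\ref{t:phA} and~\ref{t:phB} from them. Section~\ref{s:loc} concerns the location of the cutoff and proves Proposition~\ref{p:rough}, Theorem~\ref{t:B} and Corollary~\ref{c:log}. Section~\ref{s:ex} shows that the window in Theorem~\ref{t:A} is attained.

\section{Preliminaries}\label{s:pre}

\subsection{Random walk and lamp preliminaries}

\begin{lem}\label{l:rw}
For all $x,y\in V$ and integers $k\ge1$,
\begin{equation}\label{e:geom}
\bbP_x(\tau_y>k\theta)\le2^{-k}\,,\qquad\|P^{k\theta}(x,\cdot)-\pi\|_{\rm TV}\le2^{-k}\,.
\end{equation}
If the base chain is lazy and reversible, then $\theta\le3H$, and there is $y\in V$ such that
\begin{equation}\label{e:qs}
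\max_x\bbP_x(\tau_y>t)\ge\rme^{-4t/H}\qquad\text{for all integers }t\ge0\,.
\end{equation}
\end{lem}

We write $Q[\phi]$ and $\Var_Q(\phi)$ for the mean and variance of $\phi$ under $Q$. For $W\subseteq V$, let $\Gamma_W\phi$ be the conditional expectation of $\phi$ under $Q$ given the lamps in $W$. Thus $\Gamma_W$ averages over the lamps outside $W$.

\begin{lem}\label{l:lamps}
Let $U,W\subseteq V$ and $A\subseteq\bbZ_q^V$.
\begin{enumerate}
\item[(1)] The function $f_U$ is monotone. If $A$ is monotone, then $g_A$ is non-decreasing with respect to inclusion.
\item[(2)] $\Gamma_Wf_U=f_{U\cap W}$.
\item[(3)] If $\phi(\sigma):=1_A(\sigma^{U\cap W})$, then $(\Gamma_W1_A)(\sigma^U)=(\Gamma_W\phi)(\sigma)$ for all $\sigma$.
\end{enumerate}
\end{lem}

\subsection{Discrete Gaussian free field preliminaries}\label{ss:gff}

This subsection is needed only for Theorem~\ref{t:B} and its corollary. The base chain is the lazy simple random walk on a connected graph with $m$ edges. Fix a vertex $v$. The DGFF pinned at $v$ is the centered Gaussian field $h$ with $h_v=0$ and $\bbE(h_x-h_y)^2=R(x,y)$. Put $M:=\bbE\max_xh_x$.

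Let $\widetilde X$ be the continuous time simple random walk started at $v$, with holding times of mean one. Its local times and its inverse local time at $v$ are
\[
L_s(x):=\frac1{\deg(x)}\int_0^s1_{\{\widetilde X_{s'}=x\}}\,{\rm d}s'\,,\qquad\varrho_t:=\inf\{s:L_s(v)\ge t\}\,.
\]
The second Ray--Knight theorem of~\cite{EKMRS} has the following one-sided form.

\begin{thm}[Lupu~\cite{Lupu}; Zhai~{\cite[Theorem~3.1]{Zhai}}]\label{t:dom}
For every $t>0$, the field $\big(\sqrt{2L_{\varrho_t}(x)}:x\in V\big)$ is stochastically dominated by the field $\big((h_x+\sqrt{2t})_+:x\in V\big)$.
\end{thm}

Expected hitting and cover times of the lazy walk are twice those of $\widetilde X$. In our normalization, the main theorem of~\cite{DLP} and the corollary of~\cite[Theorem~1.1]{Zhai} therefore give
\begin{equation}\label{e:cov}
c\,mM^2\le\tcov\le\Big(1+C\sqrt{H/\tcov}\Big)\,2mM^2\,.
\end{equation}
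The commute time identity gives $2m\max R\le H\le4m\max R$. In Gaussian terms, the criterion of Theorem~\ref{t:A} is thus $\max_{x,y}R(x,y)=o(M^2)$.

\section{Two key technical lemmas}\label{s:key}

\subsection{Thinning Lemma}

In the next statement $\bbE$ refers to the randomness of $W$ and $\phi$, and not to the lamps.

\begin{lem}[Thinning Lemma]\label{l:thin}
Let $W$ be a random subset of $V$ with $\bbP(x\in W)\le\delta$ for all $x\in V$.
\begin{enumerate}
\item[(1)] For every deterministic real function $\phi$ on $\bbZ_q^V$,
\[
\bbE\Var_Q(\Gamma_W\phi)\le\delta\Var_Q(\phi)\,.
\]
\item[(2)] For every bounded random real function $\phi$ on $\bbZ_q^V$, which may depend on $W$,
\[
\Var_Q\big(\bbE[\Gamma_W\phi]\big)\le\delta\,\bbE\Var_Q(\phi)\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Expand $\phi=\sum_\xi\widehat\phi(\xi)\chi_\xi$ in the characters $\chi_\xi(\sigma)=\exp\big(\frac{2\pi{\rm i}}q\sum_x\xi(x)\sigma(x)\big)$, where $\xi\in\bbZ_q^V$. These form an orthonormal basis of $L^2(Q)$, so $\Var_Q(\phi)=\sum_{\xi\ne0}|\widehat\phi(\xi)|^2$. With $S_\xi:=\{x:\xi(x)\ne0\}$ we have
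\[
\Gamma_W\chi_\xi=1_{\{S_\xi\subseteq W\}}\chi_\xi\,,\qquad\text{and}\qquad\bbP(S_\xi\subseteq W)\le\delta\quad\text{for }\xi\ne0\,.
\]
Part (1) follows at once. For part (2), the coefficient of $\bbE[\Gamma_W\phi]$ at $\xi\ne0$ satisfies
\[
\Big|\bbE\big[1_{\{S_\xi\subseteq W\}}\widehat\phi(\xi)\big]\Big|^2\le\bbP(S_\xi\subseteq W)\,\bbE|\widehat\phi(\xi)|^2\le\delta\,\bbE|\widehat\phi(\xi)|^2
\]
by the Cauchy--Schwarz inequality. Now sum over $\xi\ne0$.
\end{proof}

\subsection{Concentration Lemma}

A family $\cU$ of subsets of $V$ is \emph{increasing} if it contains all supersets of its members.

\begin{lem}[Concentration Lemma]\label{l:conc}
Let $\cU$ be an increasing family with $\emptyset\notin\cU$, and let $T:=\min\{t\ge0:U_t\notin\cU\}$. Then for all $x,y\in V$ and $\ell>0$ we have $|\bbE_xT-\bbE_yT|\le H$ and
\begin{equation}\label{e:conc}
\bbP_x\big(T\ge\bbE_xT+u_\ell\big)\le\rme^{-\ell}\,,\qquad\bbP_x\big(T\le\bbE_xT-u_\ell\big)\le\rme^{-\ell}\,.
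\end{equation}
\end{lem}

The family of all non-empty sets gives $T=\taucov$.

\begin{proof}
For $z\in V$ and $U\subseteq V$ define
\[
\psi(z,U):=\bbE_z\min\big\{t\ge0:U\setminus\{X_0,\dots,X_t\}\notin\cU\big\}\,,\qquad\psi^*(U):=\max_z\psi(z,U)\,.
\]
Both are non-decreasing in $U$, bounded by $\tcov$, and equal to zero when $U\notin\cU$. Moreover $\psi(z,U)=\psi(z,U\setminus\{z\})$. Running the chain from $z'$ until it hits $z$, and then using the strong Markov property and monotonicity in $U$, we get $\psi(z',U)\le H+\psi(z,U)$. Hence
\begin{equation}\label{e:osc}
0\le\psi^*(U)-\psi(z,U)\le H\qquad\text{for all }z,U\,.
\end{equation}
Since $\bbE_xT=\psi(x,V)$, this proves the first claim.

Now work under $\bbP_x$ and put
\[
\psi_t:=\psi(X_t,U_t)\,,\qquad D_t:=\psi^*(U_t)-\psi_t\,,\qquad Y_t:=\psi^*(U_t)-\psi_{t+1}\,.
\]
As $U_{t+1}=U_t\setminus\{X_{t+1}\}$, we have $\psi_{t+1}=\psi(X_{t+1},U_t)$. So both $D_t$ and $Y_t$ lie in $[0,H]$ by~\eqref{e:osc}. On $\{t<T\}$ the Markov property gives $\bbE[\psi_{t+1}\,|\,\cF_t]=\psi_t-1$, and so on this event
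\[
\overline Y_t:=\bbE[Y_t\,|\,\cF_t]=D_t+1\,.
\]

We record two pathwise facts. First, $\overline Y_t-Y_t=1+\psi_{t+1}-\psi_t$ for $t<T$, while $\psi_0=\bbE_xT$ and $\psi_T=0$. Therefore
\begin{equation}\label{e:lin}
\sum_{t<T}\big(\overline Y_t-Y_t\big)=T-\bbE_xT\,.
\end{equation}
Second, $Y_t-D_{t+1}=\psi^*(U_t)-\psi^*(U_{t+1})\ge0$, which gives
\[
Y_t^2-D_{t+1}^2\le2H\big(\psi^*(U_t)-\psi^*(U_{t+1})\big)\,.
\]
Using also $\overline Y_t^{\,2}\ge D_t^2$ and $D_T=0$, we can telescope to obtain
\begin{equation}\label{e:quad}
\sum_{t<T}\big(Y_t^2-\overline Y_t^{\,2}\big)\le D_T^2-D_0^2+2H\psi^*(U_0)\le2w^2\,.
\end{equation}

Let $|\lambda|\le1/(8H)$ and $\beta:=4\lambda^2$. For $t<T$ set
\[
\zeta_t:=\lambda\big(\overline Y_t-Y_t\big)-\beta\big(Y_t^2-\overline Y_t^{\,2}\big)=\big(\overline Y_t-Y_t\big)\big(\lambda+\beta(Y_t+\overline Y_t)\big)\,.
\]
Since $Y_t,\overline Y_t\in[0,H]$ and $2\beta H\le|\lambda|$, we have $|\zeta_t|\le2|\lambda||Y_t-\overline Y_t|\le1/4$. Consequently
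\[
\bbE[\zeta_t\,|\,\cF_t]=-\beta\Var(Y_t\,|\,\cF_t)\,,\qquad\bbE[\zeta_t^2\,|\,\cF_t]\le\beta\Var(Y_t\,|\,\cF_t)\,.
\]
The inequality $\rme^\zeta\le1+\zeta+\zeta^2$, valid for $|\zeta|\le1$, now shows that $\bbE[\rme^{\zeta_t}\,|\,\cF_t]\le1$ on $\{t<T\}$. Thus $j\mapsto\exp\big(\sum_{t<j\wedge T}\zeta_t\big)$ is a supermartingale. By Fatou's lemma,~\eqref{e:lin} and~\eqref{e:quad},
\[
\bbE_x\,\rme^{\lambda(T-\bbE_xT)}\le\rme^{8\lambda^2w^2}\qquad\text{for }|\lambda|\le\frac1{8H}\,.
\]
For $u>0$, Markov's inequality with $|\lambda|=\min\{u/(16w^2),1/(8H)\}$ bounds the probability of a deviation of size $u$, in either direction, by
\[
\exp\Big(-\min\Big\{\frac{u^2}{32w^2},\frac u{16H}\Big\}\Big)\,.
\]
For $u=u_\ell$ this is at most $\rme^{-\ell}$.
\end{proof}

\section{Proofs of Theorem~\ref{t:phA} (Phase A) and Theorem~\ref{t:phB} (Phase B)}\label{s:phases}

\subsection{Proof of Theorem~\ref{t:phA}}

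Let $\cU:=\{U:g_A(U)\ge\eps/4\}$. This family is increasing by Lemma~\ref{l:lamps}, and it does not contain $\emptyset$ because $g_A(\emptyset)=Q(A)<\eps/4$. Let $T$ be as in the Concentration Lemma. As $U_j$ decreases with $j$, we have $\{T>j\}=\{g_A(U_j)\ge\eps/4\}$. Therefore
\[
\bbP_y(T>t)\ge\bbE_y\,g_A(U_t)-\eps/4\ge\eps/4>\rme^{-\ell}\,.
\]
The first bound in~\eqref{e:conc} forces $\bbE_yT>t-u_\ell$. It follows that $\bbE_xT>t-u_\ell-H\ge t'+u_\ell$. The second bound in~\eqref{e:conc} then gives $\bbP_x(T\le t')\le\rme^{-\ell}=\eps/8$. \qed

\subsection{Proof of Theorem~\ref{t:phB}}

\begin{proof}[Proof of part (1)]
Write $t':=t+2s$. By~\eqref{e:planted}, the density of $(\sigma_{t'},X_{t'})$ with respect to $\Pi$ is
\[
p(\sigma,z)=\pi(z)^{-1}\,\bbE_y\big[f_{U_{t'}}(\sigma)\,;\,X_{t'}=z\big]\,,
\]
which is monotone in $\sigma$ for each $z$. The sets $B_z:=\{\sigma:p(\sigma,z)>1\}$ are therefore monotone, and
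\begin{equation}\label{e:tv}
d_y(t')=\bbE_y\,g_{B_{X_{t'}}}(U_{t'})-\sum_z\pi(z)Q(B_z)\,.
\end{equation}

We first decouple the two phases. By~\eqref{e:geom}, the law of $X_{t+s}$ given $\cF_t$ is within $\delta$ of $\pi$. On an enlarged space we can thus construct a stationary copy $X'=(X'_0,\dots,X'_s)$ of the base chain, independent of $\cF_t$, such that $X'_j=X_{t+s+j}$ for all $j\le s$ with probability at least $1-\delta$. Let $W$ be the set of points not visited by $X'$. By~\eqref{e:geom}, each point belongs to $W$ with probability at most $\delta$.

When the two paths agree, $X_{t'}=X'_s$ and $U_{t'}\subseteq U_t\cap W$. Let $f:=\bbE_yf_{U_t}$ be the density of $\sigma_t$. Using part (1) of Lemma~\ref{l:lamps}, and then conditioning on $X'$ and using part (2) of that lemma, we get
\begin{equation}\label{e:dec}
\bbE_y\,g_{B_{X_{t'}}}(U_{t'})\le\delta+\bbE\,g_{B_{X'_s}}(U_t\cap W)=\delta+\bbE\,Q\big[1_{B_{X'_s}}\Gamma_Wf\big]\,.
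\end{equation}

Define $A:=\{f>\delta^{-1/2}\}$. This set is monotone, and $Q(A)\le\delta^{1/2}$ because $Q[f]=1$. The truncated density $f_0:=f1_{A^c}$ satisfies $Q[f_0]\le1$ and $\Var_Q(f_0)\le\delta^{-1/2}$. For any set $B$ of configurations,
\begin{align*}
Q\big[1_B\Gamma_W(f1_A)\big]&\le Q[f1_A]=\bbE_y\,g_A(U_t)\,,\\
Q\big[1_B\Gamma_Wf_0\big]&\le Q(B)+\tfrac12\sqrt{\Var_Q(\Gamma_Wf_0)}\,,
\end{align*}
where the second line is the Cauchy--Schwarz inequality for the covariance. Take $B=B_{X'_s}$ and average over $X'$. Since $X'_s$ has law $\pi$, Jensen's inequality and part (1) of the Thinning Lemma bound the right-hand side of~\eqref{e:dec} by
\[
\delta+\bbE_y\,g_A(U_t)+\sum_z\pi(z)Q(B_z)+\tfrac12\delta^{1/4}\,.
\]
With~\eqref{e:tv} this gives $d_y(t')\le\bbE_y\,g_A(U_t)+2\delta^{1/4}$.
\end{proof}

\begin{proof}[Proof of part (2)]
Let $F(\sigma,z)$ be the probability that the lamplighter chain started at $(\sigma,z)$ has its lamps in $A$ after $s$ steps. We use $\{F>a/4\}$ as a test at time $t$. By stationarity $\int F\,{\rm d}\Pi=Q(A)$, so
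\begin{equation}\label{e:null}
\Pi(F>a/4)\le4Q(A)/a\,.
\end{equation}

Condition on $\cF_t$, and write $U:=U_t$ and $z:=X_t$. Then $\sigma_t$ is distributed as $\sigma^U$ with $\sigma\sim Q$. Let $W$ be the set missed by $s$ steps of the base chain started at $z$, as in~\eqref{e:split}, and write $\bbE_W$ for the expectation over $W$. These steps keep the lamps in $W$ and refresh all others, so $F(\cdot,z)=\bbE_W[\Gamma_W1_A]$. By part (3) of Lemma~\ref{l:lamps},
\[
F(\sigma^U,z)=\bbE_W[\Gamma_W\phi_W](\sigma)\,,\qquad\text{where }\phi_W(\sigma):=1_A(\sigma^{U\cap W})\,.
\]
We have $Q[\phi_W]=g_A(U\cap W)$ and $\Var_Q(\phi_W)\le1/4$. By~\eqref{e:geom}, each point belongs to $W$ with probability at most $\delta$. Part (2) of the Thinning Lemma and~\eqref{e:split} therefore give
\begin{equation}\label{e:meanvar}
\bbE_x\big[F(\sigma_t,X_t)\,\big|\,\cF_t\big]=\bbE_x\big[g_A(U_{t+s})\,\big|\,\cF_t\big]\,,\qquad\Var\big(F(\sigma_t,X_t)\,\big|\,\cF_t\big)\le\frac\delta4\,.
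\end{equation}

By Markov's inequality, outside an $\cF_t$-measurable event of probability at most $2\bbP_x(g_A(U_{t+s})<a)$ we have $\bbP_x(g_A(U_{t+s})\ge a\,|\,\cF_t)\ge1/2$. The conditional mean in~\eqref{e:meanvar} is then at least $a/2$. Chebyshev's inequality yields
\[
\bbP_x\big(F(\sigma_t,X_t)\le a/4\big)\le2\,\bbP_x\big(g_A(U_{t+s})<a\big)+\frac{4\delta}{a^2}\,.
\]
Comparing with~\eqref{e:null} completes the proof.
\end{proof}

\section{Location of the cutoff}\label{s:loc}

\subsection{Proof of Proposition~\ref{p:rough}}

On $\{\taucov\le t\}$ the lamps at all later times are uniform given the base chain. Hence, by~\eqref{e:geom},
\[
d_x(t+3\theta)\le\bbP_x(\taucov>t)+1/8\,.
\]
Taking $t=\lceil\tcov+u_{\log8}\rceil$ and using the Concentration Lemma gives the upper bound in~\eqref{e:rough}.

For the lower bound let $t:=\tmix\ge1$, and choose $x$ with $\bbE_x\taucov=\tcov$. Let $f$ and $f'$ be the densities of the lamps at time $t$, for the chain started at $x$ with all lamps equal to $0$ and with all lamps equal to $1$, respectively. Both laws are within $1/4$ of $Q$, so $Q[f\wedge f']\ge1/2$. If $U,U'$ are independent copies of $U_t$, then
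\begin{align*}
Q[ff']&=\bbE\Big[q^{|U|+|U'|}\,Q\big(\sigma\equiv0\text{ on }U,\ \sigma\equiv1\text{ on }U'\big)\Big]\\
&=\bbP(U\cap U'=\emptyset)\,.
\end{align*}
Therefore $\bbP(U\cap U'=\emptyset)\ge Q[f\wedge f']^2\ge1/4$. A single walk from $x$ contains two such independent runs: the first $t$ steps, and the $t$ steps that follow the next visit to $x$. The wait between them exceeds $8H$ with probability at most $1/8$. So $\bbP_x(\taucov\le2t+8H)\ge1/8>\rme^{-3}$, and~\eqref{e:conc} gives $\tcov\le2t+8H+u_3\le2t+Cw$.

Finally, for $t\ge1$ the lamp at $y$ equals zero with probability $q^{-1}+(1-q^{-1})\bbP_x(\tau_y>t)$. In the lazy reversible case,~\eqref{e:qs} then gives $\max_xd_x(t)\ge\frac12\rme^{-4t/H}$, which implies~\eqref{e:tail}. \qed

\subsection{Comparison with the extremes of the DGFF}

We use the setting of Subsection~\ref{ss:gff}. The next lemma uses the DGFF to bound from below the time during which some member of a given collection of sets stays entirely unvisited.

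\begin{lem}\label{l:gff}
Let $(B_x:x\in V)$ be non-empty sets of vertices with $R(x,y)\le r$ for all $y\in B_x$. Let $T$ be the first time by which the lazy walk has visited every $B_x$. Then
\[
\bbE_vT\ge2m\big(M-2\sqrt{r\log n}\big)_+^2-H\,.
\]
\end{lem}

\begin{proof}
Let $\widetilde T$ be the corresponding time for $\widetilde X$, and let $\widetilde T^+$ be the first time from $\widetilde T$ on at which $\widetilde X$ is at $v$. We measure time by the local time at $v$, and put $\Theta:=L_{\widetilde T}(v)=L_{\widetilde T^+}(v)$. By the occupation identity for stopping times at which the walk is back at its starting point~\cite[Chapter~2]{AF}, $\bbE\widetilde T^+=2m\,\bbE\Theta$. Since $\bbE_vT=2\bbE\widetilde T$ and $2\bbE(\widetilde T^+-\widetilde T)\le H$,
\begin{equation}\label{e:repar}
\bbE_vT\ge4m\,\bbE\Theta-H\,.
\end{equation}

Define $\Xi:=\max_x\min_{y\in B_x}(-h_y)$. If $\Theta<t$, then $\widetilde T<\varrho_t$, so every $B_x$ contains a vertex $y$ with $L_{\varrho_t}(y)>0$. This is an increasing event of the local time field. By Theorem~\ref{t:dom},
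\[
\bbP(\Theta<t)\le\bbP\big(\forall x\ \exists y\in B_x:\ h_y>-\sqrt{2t}\,\big)=\bbP\big(\Xi<\sqrt{2t}\,\big)\qquad\text{for all }t>0\,.
\]
Hence $2\bbE\Theta\ge\bbE[\Xi_+^2]\ge(\bbE\Xi)_+^2$. On the other hand,
\[
\Xi\ge\max_x(-h_x)-\max_x\max_{y\in B_x}(h_y-h_x)\,.
\]
The last maximum is over at most $n^2$ centered Gaussian variables of variance at most $r$, so its mean is at most $2\sqrt{r\log n}$. Thus $\bbE\Xi\ge M-2\sqrt{r\log n}$, and the claim follows from~\eqref{e:repar}.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:B} and Corollary~\ref{c:log}}

\begin{proof}[Proof of Theorem~\ref{t:B}]
The upper bound is~\eqref{e:rough}, since $\theta\le3H\le3w$. For the lower bound put $B_x:=\{y:R(x,y)\le r\}$, and let $A$ be the set of configurations that vanish on some $B_x$. As $|B_x|\ge2\log_qn$, we have $Q(A)\le n\cdot n^{-2}\le1/4$.

Let $T$ be as in Lemma~\ref{l:gff}. It is the exit time of $U_t$ from the increasing family of sets that contain some $B_x$, and $\sigma_t\in A$ whenever $T>t$. By the Concentration Lemma, for every integer $0\le t\le\bbE_vT-u_{\log4}$,
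\[
d_v(t)\ge\bbP_v(T>t)-Q(A)\ge1/2\,.
\]
Therefore $\tmix\ge\bbE_vT-Cw$.

By~\eqref{e:cov}, $2mM^2\ge t^*:=(\tcov-Cw)_+$. With $b:=8mr\log n$, Lemma~\ref{l:gff} gives
\[
\bbE_vT+H\ge\big(\sqrt{t^*}-\sqrt b\,\big)_+^2\ge t^*-2\sqrt{t^*b}\ge\tcov-Cw-2\sqrt{\tcov\,b}\,.
\]
This proves the lower bound in~\eqref{e:B}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:log}]
Constants in this proof depend on $K$. In a connected graph a ball of integer radius $j\le n$ contains at least $j$ vertices, so $r\le C\log\log n$. Also $H\le4m\max R\le Cm\log n$.

The volume bound allows us to choose greedily $\sqrt n$ vertices at mutual distances at least $n^c$. Their mutual resistances are at least $c\log n$, so Sudakov's minoration gives $M\ge c\log n$. By~\eqref{e:cov}, $\tcov\ge cm(\log n)^2$. Inserting these estimates into~\eqref{e:B} and~\eqref{e:A} proves the claim.
\end{proof}

\section{Sharpness of the window}\label{s:ex}

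Consider the lazy reversible chain on $\{1,\dots,N\}\times\{0,1\}$ that stays put with probability $1/2$ and otherwise makes a \emph{move}. In a move the first coordinate is resampled uniformly and, independently, the second coordinate (the \emph{side}) flips with probability $1/N$. Each step hits a given other point with probability at most $1/N$, while $4N$ steps do so with probability bounded below. So $\thit\asymp N$. Matthews' upper bound and the coupon collector lower bound give $\tcov\asymp N\log N$, and hence $w\asymp N\sqrt{\log N}$.

\begin{prop}\label{p:ex}
Take $q=2$ and let $\cN$ be a standard Gaussian variable. For every $\lambda>0$, uniformly in the starting point $x$,
\[
\lim_{N\to\infty}d_x\Big(\big\lfloor2N\log N+2\lambda N\sqrt{\log N}\big\rfloor\Big)=\bbP(|\cN|>\lambda)\,.
\]
In particular, for small fixed $\eps$ and all large $N$, the left-hand side of~\eqref{e:A} is at least $c\sqrt{\thit\tcov\log(1/\eps)}$.
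\end{prop}

\begin{proof}
Let $t$ be the time in the statement. Let $\mathcal G$ be the $\sigma$-algebra generated by the times of the moves and by the side process up to time $t$. Let $J_i$ count the moves before the last one that land on side $i$. Then
\[
J_0+J_1=N\log N+\lambda N\sqrt{\log N}+O_{\bbP}\big(\sqrt{N\log N}\big)\,.
\]
Measured in moves, the sojourns on the two sides are independent geometric variables of mean $N$, and there are about $\log N$ of them. By the central limit theorem for alternating renewal processes, $(J_0-J_1)/(N\sqrt{\log N})\Rightarrow\cN$. Therefore
\[
\frac{J_0\wedge J_1-\frac12N\log N}{\frac12N\sqrt{\log N}}\Longrightarrow\lambda-|\cN|\,.
\]
Put $\omega:=(\log N)^{1/4}$ and define
\[
E_+:=\big\{J_0\wedge J_1\ge\tfrac12N\log N+\omega N\big\}\,,\qquad E_-:=\big\{J_0\wedge J_1\le\tfrac12N\log N-\omega N\big\}\,.
\]
Then $\bbP(E_+)\to\bbP(|\cN|<\lambda)$ and $\bbP(E_-)\to\bbP(|\cN|>\lambda)$.

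Condition on $\mathcal G$, and first refresh only the lamps reached by the $J_0+J_1$ counted moves. The two sides are then independent. If $U,U'$ are independent copies of the set missed on side $i$, the density of the lamps on that side has second moment
\[
\bbE\,2^{|U\cap U'|}=\sum_{S\subseteq\{1,\dots,N\}}\Big(1-\frac{|S|}N\Big)^{2J_i}\le\exp\big(N\rme^{-2J_i/N}\big)\,.
\]
On $E_+$ this is $1+o(1)$, so these lamps are within $o(1)$ of uniform. The first coordinate of $X_t$ is uniform and independent of them, and refreshing the lamps at $X_0$ and $X_t$ does not increase the distance. Unconditionally, the side of $X_t$ is asymptotically uniform. Hence $\bbP_x((\sigma_t,X_t)\in B)\le\bbP(E_+^c)+\Pi(B)+o(1)$ uniformly over sets $B$. This is the required upper bound.

On $E_-$, the number of unvisited points on the less visited side has conditional mean at least $(1-o(1))\rme^\omega\sqrt N$. Its conditional variance is at most its mean, by negative correlation. Thus $|U_t|\ge\frac12\rme^\omega\sqrt N$ with conditional probability $1-o(1)$. Given $U_t$, the number of zero lamps has mean $N+|U_t|/2$ and variance at most $N$. It therefore exceeds $N+\frac18\rme^\omega\sqrt N$ with probability at least $\bbP(E_-)-o(1)$, whereas under $Q$ it does so with probability $o(1)$. This is the matching lower bound.

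The last assertion follows because the solution of $\bbP(|\cN|>\lambda)=\eps$ is asymptotic to $\sqrt{2\log(1/\eps)}$ as $\eps\to0$.
\end{proof}

\appendix
\section{Appendix: Proofs of preliminary statements}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:rw}]
Markov's inequality gives $\bbP_x(\tau_y>\theta)\le H/\theta\le1/2$ for all $x$. Iterating with the Markov property proves the first bound in~\eqref{e:geom}. The second is the standard consequence of~\eqref{e:theta} and submultiplicativity~\cite[Chapter~4]{LP}.

For lazy reversible chains we use two results from~\cite[Chapter~10]{LP}. The base chain is within $1/4$ of $\pi$ after at most $2\max_y\bbE_\pi\tau_y+1$ steps, and $H\le2\max_y\bbE_\pi\tau_y$. The first gives $\theta\le2H+1\le3H$.

By the second we may choose $y$ with $\bbE_\pi\tau_y\ge H/2$. Let $P_y$ be the restriction of $P$ to $V\setminus\{y\}$, and let $\gamma$ be its spectral radius. Laziness and irreducibility give $1/2\le\gamma<1$. As $P_y$ is self-adjoint on $\ell^2(\pi)$,
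\[
\bbP_\pi(\tau_y>t)=\langle1,P_y^t1\rangle_\pi\le\gamma^t\,.
\]
Summing over $t$ shows that $H/2\le1/(1-\gamma)$. Finally,
\[
\max_x\bbP_x(\tau_y>t)=\|P_y^t\|_{\infty\to\infty}\ge\gamma^t\ge\rme^{-2(1-\gamma)t}\ge\rme^{-4t/H}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lamps}]
Monotonicity of $f_U$ is clear from its formula. Since $\cZ(\sigma^U)=\cZ(\sigma)\cup U$, the indicator $1_A(\sigma^U)$ is non-decreasing in $U$ for monotone $A$. Its mean under $Q$ is $g_A(U)$, which proves (1).

For (2), write $f_U=\prod_{x\in U}q1_{\{\sigma(x)=0\}}$. The factors are independent under $Q$ and have mean one, so $\Gamma_W$ removes those with $x\notin W$.

For (3), both sides equal the probability that $A$ contains the random configuration which is zero on $U\cap W$, agrees with $\sigma$ on $W\setminus U$, and is uniform outside $W$.
\end{proof}

\end{document}
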